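\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\V}{\mathbb V}
\newcommand{\HH}{\mathbb H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\tr}{\mathsf T}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Cl}{Cl}

\begin{document}
\title{Kuga--Satake correspondences in Picard number ten}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Kuga--Satake correspondence is algebraic for an explicit $7$-dimensional family of $K3$ surfaces, whose very general member has Picard number $10$ and Hodge group $\SO(2,10)$. These surfaces are dominated by products of two curves, which we obtain by lifting a Stokes matrix to the spin group. The Hodge conjecture follows for all powers of the very general member and of its Kuga--Satake variety.
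\end{abstract}

\section{Introduction}

The surfaces of Schoen \cite{Sc2}, for which Rito, Roulleau and Sarti found equations in \cite{RRS}, owe much of their interest to the Hodge conjecture. The class of a general Schoen surface in its Albanese fourfold is {\it exceptional}: it is not a polynomial in divisor classes. The problem behind these examples is to find cycles for the exceptional classes of any abelian variety. It has now been solved in dimension at most $5$ by Markman \cite{Mk}, and for varieties of CM type by OpenAI (\cite{O1}, see also \cite{Mi}).

Apart from Weil classes, the best known source of exceptional classes is the Kuga--Satake construction. If $X$ is a $K3$ surface with transcendental space $T\subset H^2(X,\Q)$, the Clifford algebra of $T$ is the first cohomology group of an abelian variety $A$, and Clifford multiplication gives an embedding of Hodge structures
\[
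\kappa:T\longrightarrow H^1(A,\Q)\otimes H^1(A,\Q).
\]
The Hodge conjecture predicts that $\kappa$ is induced by a cycle on $X\times A\times A$ (see \cite{vG}).

This is known for few surfaces. Morrison \cite{Mo} treated Kummer surfaces. In Picard number $16$, Paranjape \cite{Pa} treated the double planes branched over six lines by covering them with the square of a curve; more $4$-dimensional families are due to Ingalls, Logan and Patashnick \cite{ILP} and to Floccari \cite{Fl}. The recent preprint \cite{O2} reaches a $6$-dimensional family of Picard number $14$. Some larger families with a non-symplectic automorphism of order $3$ have been related to abelian varieties \cite{BL}, but their Hodge groups are unitary. A proof for all $K3$ surfaces was announced in October 2026 and withdrawn because of a sign error (\cite{O3}, see \cite{LS}); we make no use of it. To our knowledge, the algebraicity of $\kappa$ was not known for any $K3$ surface with Hodge group $\SO(T)$ and $\dim T>8$.

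Our main result (Theorem \ref{thmK3}) concerns the $K3$ surfaces
\begin{equation}\label{eqK3}
y^2=x^3+q(s)^2\,a(s^2)\,x+q(s)^3\,b(s^2),
\end{equation}
where $a,b,q$ are polynomials of degrees at most $2,3,2$. They have $7$ moduli, and the very general one has $\dim T=12$ and Hodge group $\SO(T)$. We prove that {\it every $K3$ surface in this family is dominated by a product of two curves and has an algebraic Kuga--Satake correspondence}. For the very general member we deduce the Hodge conjecture on all the products $X^k\times A^l$. Here $A$ has two simple factors $A^\pm$, of dimension $16$ and with endomorphism ring $\Z$, and we obtain surfaces with exceptional class in $A^+\times A^-$.

The surfaces \eqref{eqK3} are quotients of members of an infinite tower of elliptic surfaces, of unbounded geometric genus, and we show that the whole tower is dominated by products of curves (Theorem \ref{thmDPC}). The idea is as follows. At the bottom of the tower is an elliptic surface $Y\to E$ over an elliptic curve, symmetric under $-1$, with nodal fibres over twelve points $\pm c_1,\dots,\pm c_6$. The intersection numbers of its vanishing cycles form a triangular matrix, the Stokes matrix, and the symmetry forces this matrix to lie in a split orthogonal group. We lift it to the spin group. Its images in the two half-spin representations turn out to be the Stokes matrices of two local systems of rank $8$ with {\it finite} monodromy. Riemann's existence theorem then gives two curves $C^\pm\to E$, branched over the points $\frac12(\pm c_1\pm\dots\pm c_6)$. Clifford multiplication shows that $Y$ is a factor of the relative Jacobian of the sum map $C^+\times C^-\to E$.

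Fibring a product of curves by a group law in order to dominate a whole tower is an idea of Berger \cite{Be}. The tensor structure on Stokes matrices comes from the Fourier transform, as studied by Katz \cite{Ka} and Malgrange \cite{Ma}, and a similar passage from an orthogonal connection to its half-spin companion occurs in quantum cohomology \cite{GM}. The new ingredients are the finiteness of the spinor monodromy and its use over an elliptic base.

The symmetry is essential to the method. Our family has codimension $3$ in the moduli of elliptic $K3$ surfaces with two fibres of type $I_0^*$, and we do not prove the conjecture for the general such surface.

In Section 2 we recall what we need about Stokes matrices. In Section 3 we construct the curves $C^\pm$ and the dominant map. Section 4 contains the applications to $K3$ surfaces and to the Hodge conjecture. Two specialization arguments are given in the Appendix.

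\bigskip
\noindent{\bf Notation}

The ground field is $\C$ and cycles have rational coefficients. A surface is {\it dominated by a product of curves} if it is the target of a dominant rational map from a product of two curves (cf. \cite{Sc1}). A local system on a curve minus finitely many points is identified with its direct image sheaf on the whole curve. The transpose of a matrix $S$ is $S^\tr$, and $\mathbb U$ is the hyperbolic plane. Tate twists are omitted.

\section{Stokes matrices}

Let $\cL$ be a complex local system on $\C\setminus\{c_1,\dots,c_n\}$. After a rotation of $\C$, we may and do assume that distinct points, among the finitely many under discussion, have distinct real parts. We number the $c_i$ by decreasing real part.

Let $\Psi$ be the fibre of $\cL$ at a base point far above the $c_i$. Let $M_i$ be the monodromy along the loop which descends vertically to $c_i$ and goes around it counterclockwise. Put
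\[
\Phi_i=\im(1-M_i),\qquad \Phi=\bigoplus\Phi_i,
\]
and give $\Phi_i$ the {\it degree} $c_i$. Let $U:\Psi\to\Phi$ have components $1-M_i$ and let $V:\Phi\to\Psi$ be the sum of the inclusions. Let $S_+$ be the identity plus the part of $UV$ strictly above the block diagonal, and let $S_-=S_+-UV$. The graded space $\Phi$ with the pair $(S_+,S_-)$ is the {\it Stokes datum} of $\cL$. Direct sums and tensor products of Stokes data are formed in the obvious way, degrees being added in a tensor product.

The identity $1-M_1\cdots M_k=\sum_{i\le k}M_1\cdots M_{i-1}(1-M_i)$ gives
\begin{equation}\label{eqtel}
VS_+^{-1}|_{\Phi_i}=M_1\cdots M_{i-1}|_{\Phi_i},\qquad M_1\cdots M_n=1-VS_+^{-1}U.
\end{equation}
The last operator is the monodromy along a large circle.

\begin{theorem}[\cite{Ka,Ma,DHMS}]\label{thmFourier}
Let $\cL,\cL',\cL''$ be local systems as above, with $\cL$ irreducible and non-trivial. Suppose that the Stokes datum of $\cL$ is a direct summand of the tensor product of those of $\cL'$ and $\cL''$. Then, outside a finite set, $\cL$ is a Jordan--H\"older factor of the local system
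\[
z\longmapsto H^1_c\big(\C_t,\ \cL'(t)\otimes\cL''(z-t)\big).
\]
\end{theorem}

Let us indicate how this is contained in the references. The Fourier transform of a regular holonomic $\mathcal D$-module on $\C$ restricts to a connection on $\C^*$, regular at $0$, which is determined by its Stokes structure at $\infty$. For the module attached to $\cL[1]$ this structure is the datum above, by \cite[Chapter XII]{Ma} or \cite[\S5]{DHMS}. The Fourier transform takes convolution to tensor product \cite[Chapter 12]{Ka}. Finally, restriction to $\C^*$ is exact and kills only the transforms of constant sheaves.

We shall use the following way of prescribing a Stokes datum.

\begin{lemma}\label{lemrefl}
Let $\Phi$ be a $\C$-graded vector space with a finite homogeneous basis, and let $\Sigma$ be a matrix such that $\Sigma-1$ strictly increases the real part of the degree. Put $G=\Sigma+\Sigma^\tr$ and $\Psi=\Phi/\ker G$. Consider the local system with fibre $\Psi$ whose monodromy at $c$ is the product of the $G$-reflections in the basis vectors of degree $c$. Its Stokes datum is $(\Phi,\Sigma,-\Sigma^\tr)$.
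\end{lemma}

\begin{proof}
The basis vectors $\alpha$ of degree $c$ are mutually orthogonal and satisfy $G(\alpha,\alpha)=2$. So they are independent in $\Psi$, and $1-M_c=\sum_\alpha G(\alpha,\cdot)\,\alpha$. Hence $UV=G$.
\end{proof}

\section{The construction}

This section is devoted to the proof of:

\begin{theorem}\label{thmDPC}
Let $a,b\in\C[u]$ have degrees at most $2$ and $3$, with $4a^3+27b^2\neq0$. Let $g$ be a cubic polynomial with distinct roots and let $E$ be the elliptic curve $w^2=g(u)$. For every connected finite \'etale cover $E'\to E$, the elliptic surface
\[
y^2=x^3+a(u)x+b(u)
\]
over $E'$ is dominated by a product of curves.
\end{theorem}

We first work with parameters for which all the singular fibres lie over a small disc of $E$. The general case is deduced in Section \ref{secproduct}.

\subsection{The surface $Y$}\label{secY}

Suppose that $4a^3+27b^2$ has six distinct non-zero roots, and choose $r$ such that they lie in $|u|<r^2$. Then
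\[
R:\quad y^2=x^3+a(s^2)x+b(s^2)
\]
is a rational elliptic surface with twelve nodal fibres and a smooth fibre over $s=\infty$. It has the involution $\iota(x,y,s)=(x,y,-s)$.

Let $g=u(1-\epsilon_1u)(1-\epsilon_2u)$, with $\epsilon_1,\epsilon_2$ small, distinct and non-zero, and take $(0,0)$ as the origin of $E$. Near the origin we have the coordinate $s=\sqrt u$ and the flat coordinate
\[
t=\int_0^s\frac{ds}{\sqrt{(1-\epsilon_1s^2)(1-\epsilon_2s^2)}},
\]
in which the group law is addition. The function $t(s)$ is odd and tends to $s$, uniformly on compact sets, as the $\epsilon_i$ tend to $0$. Write $D_\lambda=\{|t|<\lambda\}$ and $\rho=10r$. We take the $\epsilon_i$ so small that $D_{6\rho}$ embeds in $E$ and $\{|s|\le r\}\subset D_{2r}$. We regard $D_{6\rho}$ as a subset both of $E$ and of $\C$.

Let $Y\to E$ be the elliptic surface
\[
u\,y^2=x^3+a(u)x+b(u),
\]
and let $\V_E$ be the local system of the $H^1$ of its fibres. Over $D_{6\rho}$ the surface $Y$ is isomorphic to a part of $R$. Its equation is equivalent to $y^2=x^3+u^2a(u)x+u^3b(u)$, which defines a smooth fibration over the disc $r^2<|u|\le\infty$. Hence $\V_E$ is constant outside $D_{2r}$. We denote by $\V$ the local system on $\C$ which agrees with $\V_E$ on $D_{6\rho}$ and is constant outside $D_{2r}$.

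\subsection{The Stokes matrix is orthogonal}

Let $c_1,\dots,c_{12}$ be the singular points of $\V$, numbered as in Section 2 after rotating $t$. Thus $c_{13-i}=-c_i$. Near each $c_i$ the vanishing cycle is a flat section of $\V$, defined up to sign. We choose the signs so that $\iota$ exchanges the sections near $c_i$ and $-c_i$; this is possible because $\iota^2=1$. Transporting these sections upwards, we get $\delta_1,\dots,\delta_{12}\in\Psi$ with
\[
M_i(x)=x-\langle\delta_i,x\rangle\delta_i,
\]
where $\langle\ ,\ \rangle$ is the intersection form with the appropriate sign.

We use the $\delta_i$ as a basis of $\Phi$. Let $S$ be the upper unitriangular integral matrix with $S_{ij}=\langle\delta_i,\delta_j\rangle$ for $i<j$. Then $UV=S-S^\tr$, so the Stokes datum of $\V$ is $(\C^{12},S,S^\tr)$. Since $M_1\cdots M_{12}=1$, the $\delta_i$ are not all proportional. Therefore $\V$ is irreducible over $\C$, the map $U$ is injective and $V$ is surjective.

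Let $J$ be the matrix with entries $1$ on the antidiagonal and $0$ elsewhere, and put $N=S^{-1}S^\tr-1$.

\begin{proposition}\label{propS}
We have:
\begin{itemize}
\item[a)] $S^\tr JS=J$;
\item[b)] $N$ has rank $2$ and $N^2=0$;
\item[c)] $x^\tr Sx\ge0$ for all real $x\in\ker N$, with equality exactly when $x\in\im N$.
\end{itemize}
\end{proposition}

\begin{proof}
a) Transport the vanishing cycle at $c_i$ downwards, and then to the base point by passing to the right of all the singular points. The result is $\delta_i'=M_1\cdots M_{i-1}\delta_i$. By \eqref{eqtel}, the intersection matrix of the $\delta_i'$ is
\[
(S^{-1})^\tr(S-S^\tr)S^{-1}=(S^{-1})^\tr-S^{-1}.
\]
The involution $\iota$ takes the downward ray from $c_i$ to the upward ray from $c_{13-i}$, and it preserves intersection numbers. So this matrix also equals $J(S-S^\tr)J$. Comparing the parts below the diagonal gives $(S^{-1})^\tr=JSJ$.

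b) We have $N=-S^{-1}UV$, so $N$ has rank $2$ and $\ker N=\ker V$. The monodromy at infinity is trivial, thus $VS^{-1}U=0$ by \eqref{eqtel}, and $N^2=0$.

c) Let $F$ be the fibre of $R$ at infinity. For integral $x\in\ker V$, the combination of Lefschetz thimbles with coefficients $x_i$ closes up to a class $\gamma_x\in H_2(R\setminus F)$, well defined modulo the class of a fibre. Every class of $H_2(R\setminus F)$ arises in this way, so $x\mapsto\gamma_x$ maps onto $F^\perp/F$, where $F^\perp\subset H_2(R)$. Moreover
\[
\gamma_x^2=-\sum_i x_i^2-\sum_{i<j}x_ix_j\langle\delta_i,\delta_j\rangle=-x^\tr Sx.
\]
This is the usual computation of the Seifert form in a distinguished basis (cf. \cite[\S2]{AGV}): when the thimbles are pushed off themselves, each critical point contributes $-1$ and each pair of paths crosses once.

Since $R$ is rational, $F^\perp/F$ is negative definite of rank $8$. So $x^\tr Sx$ is positive semidefinite on the $10$-dimensional space $\ker V$, with a radical of dimension $2$. For $x=S^{-1}Uv\in\im N$ we have $x^\tr Sx=\langle Vx,v\rangle=0$, hence the radical is $\im N$.
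\end{proof}

\subsection{The spinor lift}

Give $W=\R^{12}$, with basis $e_1,\dots,e_{12}$, the form $(v,w)=v^\tr Jw$. Its Clifford algebra, with relations $vw+wv=(v,w)$, is the endomorphism algebra of
\[
\Delta=\textstyle\bigwedge^*\langle e_1,\dots,e_6\rangle=\Delta^+\oplus\Delta^-.
\]
For $i\le6$, the vector $e_i$ acts by exterior product and $e_{13-i}$ by the corresponding contraction. We write matrices in the monomial basis of $\Delta$. Transposition is then the anti-automorphism of the Clifford algebra which sends $v\in W$ to $Jv$.

The matrix ${\rm diag}(c_1,\dots,c_{12})$ belongs to $\mathfrak{so}(W_\C)$. We grade $W_\C$ and $\Delta_\C$ by its eigenvalues. The monomials are homogeneous, and their degrees are the numbers $\frac12(\pm c_1\pm\dots\pm c_6)$, which lie in $D_\rho$.

By Proposition \ref{propS} a), $S$ is an integral point of the upper unitriangular subgroup of the split group $\SO(W)$. So it is a product of root elements
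\[
v\longmapsto v+m(e_j,v)e_i-m(e_i,v)e_j,\qquad m\in\Z,\quad i<j,\quad i+j<13.
\]
Such an element is conjugation by $1+me_ie_j\in\Spin(W)$, and $c_i+c_j$ has positive real part. Let $\Sigma\in\Spin(W)$ be the product of these lifts. It is an integral matrix preserving $\Delta^\pm$, the matrix $\Sigma-1$ strictly increases the real part of the degree, and
\[
\Sigma v\Sigma^{-1}=Sv\qquad(v\in W).
\]
Transposing, we see that $\Sigma^\tr\in\Spin(W)$ is a lift of $JS^{-1}J=S^\tr$.

The next statement is the key point.

\begin{proposition}\label{proppos}
The matrix $G=\Sigma+\Sigma^\tr$ is positive semidefinite, it has rank $8$ on each of $\Delta^\pm$, and $G\Sigma^{-1}G=0$.
\end{proposition}

\begin{proof}
Since $1+N=S^{-1}S^\tr$ is orthogonal and $N^2=0$, the operator $N$ is skew for $(\ ,\ )$. So $I=\im N$ is an isotropic plane, $\ker N=I^\perp$, and $Nv=(\eta,v)\xi-(\xi,v)\eta$ for some basis $\xi,\eta$ of $I$. The lifts of $1+N$ to $\Spin(W)$ are $\pm(1+\xi\eta)$, thus
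\begin{equation}\label{eqsign}
\Sigma\,\xi\eta=\varepsilon\Sigma^\tr-\Sigma,\qquad\varepsilon=\pm1.
\end{equation}
In particular the bilinear form $\beta(x,y)=x^\tr\Sigma\,\xi\eta\,y$ on $\Delta$ is symmetric if $\varepsilon=-1$ and alternating if $\varepsilon=1$. In both cases it induces a non-zero form on
\[
\bar\Delta=\Delta/\ker(\xi\eta).
\]
This space has dimension $16$, with even and odd parts of dimension $8$. The vectors of $I^\perp$ commute with $\xi\eta$ and those of $I$ annihilate it. So $\bar\Delta$ is a module over the Clifford algebra of the $8$-dimensional space $I^\perp/I$, and by its dimension it is absolutely irreducible.

Let $\sigma=JS$, an isometry of $W$. We have $\sigma^2=(1+N)^{-1}$. Hence $\sigma$ preserves $I$ and $I^\perp$, and it induces an involution of $I^\perp/I$. For $v\in I^\perp$,
\[
\beta(x,vy)=x^\tr(Sv)\,\Sigma\,\xi\eta\,y=\beta\big(\sigma(v)x,y\big).
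\]
Now $(v,\sigma v)=v^\tr Sv$ is positive definite on $I^\perp/I$, by Proposition \ref{propS} c). So $I^\perp/I$ has an orthogonal basis $v_1,\dots,v_8$ of eigenvectors of $\sigma$ with $(v_k,\sigma v_k)=2$. In the Clifford algebra this reads $\sigma(v_k)v_k=1$. Therefore
\[
\beta(v_kx,v_ky)=\beta(x,y).
\]
The $v_k$ anticommute and have square $\pm1$. They generate a finite group which acts absolutely irreducibly on the real vector space $\bar\Delta$. Any bilinear form invariant under such a group is a multiple of a positive definite symmetric form.

It follows that $\varepsilon=-1$ and that $\beta$ is definite on $\bar\Delta$. By \eqref{eqsign}, $G=-\Sigma\,\xi\eta$. So $G$ is semidefinite of the stated rank, and it is positive because its diagonal entries are $2$. Finally $G\Sigma^{-1}G=\Sigma(\xi\eta)^2=0$.
\end{proof}

Let $\cL^\pm$ be the local systems given by Lemma \ref{lemrefl} for the restrictions of $\Sigma$ to $\Delta_\C^\pm$. Denote their fibres by $\Psi^\pm$ and their singular sets by $Z^\pm\subset D_\rho$, and put $Z=Z^++Z^-$. The set $Z$ contains the $c_i$.

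\begin{proposition}\label{propL}
The local systems $\cL^\pm$ have finite orthogonal monodromy, trivial monodromy at infinity and no invariant vectors. On $\C\setminus Z$, the local system $\V$ embeds in the local system $\HH$ with fibres
\[
\HH_z=H^1(\PP^1,\cK_z),\qquad\cK_z=\cL^+(t)\otimes\cL^-(z-t).
\]
\end{proposition}

\begin{proof}
The monomials span a lattice in $\Psi^\pm$ on which $G$ is integral and positive definite. The monodromy group is generated by the reflections in these vectors of square $2$. So it is finite and fixes no non-zero vector. Since $U$ is injective, $V$ is surjective and $UV=G$, the relation $G\Sigma^{-1}G=0$ gives $V\Sigma^{-1}U=0$. By \eqref{eqtel}, the monodromy at infinity is trivial.

The tensor product of the Stokes data of $\cL^+$ and $\cL^-$ is
\[
\big(\Delta_\C^+\otimes\Delta_\C^-,\ \Sigma\otimes\Sigma,\ \Sigma^\tr\otimes\Sigma^\tr\big),
\]
because the two signs cancel. As a representation of the spin group,
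\[
\Delta^+\otimes\Delta^-=W\oplus\textstyle\bigwedge^3W\oplus\bigwedge^5W.
\]
The gradings are defined by an element of its Lie algebra, and $\Sigma,\Sigma^\tr$ lift $S,S^\tr$. So the Stokes datum of $\V$ is a direct summand of this tensor product.

By Theorem \ref{thmFourier}, $\V$ is a Jordan--H\"older factor of $z\mapsto H^1_c(\C,\cK_z)$. This local system is an extension of $\HH$ by a constant one, hence $\V$ is a factor of $\HH$. As the $\cL^\pm$ have finite monodromy, $\HH$ is a summand of the cohomology of a smooth projective family of curves. It is therefore semisimple \cite[4.2.6]{De1}.
\end{proof}

\subsection{From the line to the elliptic curve}

Let $\cL^\pm_E$ be the local system on $E$ which agrees with $\cL^\pm$ on $D_{6\rho}$ and is constant outside $D_\rho$. For $z\in E\setminus Z$ we again write $\cK_z$ for $\cL^+_E(t)\otimes\cL^-_E(z-t)$. Let $\HH_E$ be the local system on $E\setminus Z$ with fibres $H^1(E,\cK_z)$.

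\begin{proposition}\label{propE}
The local system $\V_E$ embeds in $\HH_E$.
\end{proposition}

\begin{proof}
We construct the embedding over $D_{3\rho}$ and then extend it.

For $z\in D_{3\rho}\setminus Z$, the sheaf $\cK_z$ is constant outside $D_{4\rho}$, with fibre $\Psi^+\otimes\Psi^-$, both on $E$ and on $\PP^1$. The exact sequences of the open set $D_{5\rho}$ and its complement read
\begin{gather*}
\Psi^+\otimes\Psi^-\longrightarrow H^1_c(D_{5\rho},\cK_z)\longrightarrow H^1(\PP^1,\cK_z)\longrightarrow0,\\
\Psi^+\otimes\Psi^-\longrightarrow H^1_c(D_{5\rho},\cK_z)\longrightarrow H^1(E,\cK_z),
\end{gather*}
with the same first arrow. So we have embeddings $\V\subset\HH\subset\HH_E$ over $D_{3\rho}\setminus Z$.

For $z$ outside the closure of $D_{2\rho}$, in $E$ or in $\C$, the discs $D_\rho$ and $z-D_\rho$ are disjoint. The compactly supported $H^1$ of $\cK_z$ on their union is the fixed vector space
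\[
P=\big(H^1_c(D_\rho,\cL^+)\otimes\Psi^-\big)\oplus\big(\Psi^+\otimes H^1_c(D_\rho,\cL^-)\big).
\]
Each element of $P$ thus defines a flat section of $\HH_E$ on all of $E\setminus\overline D_{2\rho}$, and one of $\HH$ on $\C\setminus\overline D_{2\rho}$. On the annulus $2\rho<|z|<3\rho$ these two sections correspond under $\HH\subset\HH_E$.

We claim that every flat section of $\HH$ on this annulus comes from $P$. The complement of the two discs in $\PP^1$ is a cylinder $\Omega$ on which $\cK_z$ is constant, and we have an exact sequence
\[
P\longrightarrow H^1(\PP^1,\cK_z)\stackrel{\pi}{\longrightarrow}H^1(\Omega,\cK_z)=\Psi^+\otimes\Psi^-\longrightarrow0.
\]
The map $\pi$ is onto because the $\cL^\pm$ have no coinvariants. So its Poincar\'e dual $\pi^*:\Psi^+\otimes\Psi^-\to H^1(\PP^1,\cK_z)$ is injective. When $z$ goes once around the annulus, the geometric monodromy is the identity on the two discs and the square of a Dehn twist on $\Omega$. Indeed, with $t'=z-t$, the family of cylinders has the equation
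\[
\Big(\frac1t-\frac1z\Big)\Big(\frac1{t'}-\frac1z\Big)=\frac1{z^2}.
\]
By the Picard--Lefschetz formula, the monodromy of $\HH$ is $1\pm2\pi^*\pi$. Its invariants are therefore $\ker\pi$, which proves the claim.

The local system $\V$ is constant on the annulus. By the claim, its flat sections there extend to flat sections of $\HH_E$ on $E\setminus\overline D_{2\rho}$. Since $\V_E$ is constant on this set, the embedding extends to $E\setminus Z$.
\end{proof}

\subsection{The product of curves}\label{secproduct}

Let $C^\pm\to E$ be the Galois covers, by smooth projective curves, defined by the finite monodromy of $\cL^\pm_E$. Let
\[
f:C^+\times C^-\longrightarrow E
\]
be the sum of the two maps.

\begin{proposition}\label{propmap}
There is a dominant rational map $C^+\times C^-\dashrightarrow Y$ over $E$.
\end{proposition}

\begin{proof}
For $z\notin Z$, the fibre $f^{-1}(z)$ is the fibre product of two Galois covers of $E$ which have disjoint branch loci and whose groups are generated by inertia. So it is smooth and connected, and $\HH_E$ is a summand of $R^1f_*\C$ over $E\setminus Z$.

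We now use the rational structure of $\V_E$. By Proposition \ref{propE}, the space $\Hom(\V_E,R^1f_*\Q)$ is not zero. By the theorem of the fixed part \cite[4.1]{De1}, it carries a Hodge structure of weight $0$ compatible with those of the fibres. An element of type $(k,-k)$ with $k\ne0$ kills $H^{1,0}$ or $H^{0,1}$ in a fibre of $\V_E$. It is then zero, because $\V_E$ is irreducible over $\C$. So all the elements have type $(0,0)$. By \cite[4.4.3]{De1}, we get a non-zero homomorphism from the relative Jacobian of $f$ to $Y$ over $E\setminus Z$.

Let $\Gamma$ be the generic fibre of $f$, and choose a divisor $\mathfrak d$ of degree $d>0$ on $\Gamma$ defined over $\C(E)$. The map $p\mapsto dp-\mathfrak d$ sends $\Gamma$ to a curve whose differences generate its Jacobian. Its composite with our homomorphism is a non-constant map from $\Gamma$ to the generic fibre of $Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmDPC}]
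Suppose first that the parameters are as in Section \ref{secY}. The function $u$ has even divisor on $E$. So we can choose an isogeny $E''\to E$ which factors through $E'$ and on which $u$ is a square. Then $Y''=Y\times_EE''$ dominates the surface in the statement. Let $C_1,C_2$ be components of $C^+\times_EE''$ and $C^-\times_EE''$. The map of Proposition \ref{propmap} and the sum map $C_1\times C_2\to E''$ together define a dominant rational map $C_1\times C_2\dashrightarrow Y''$.

After translating $u$ and scaling $w$, any $g$ has the form $u(1-\epsilon_1u)(1-\epsilon_2u)$. We have proved the theorem for $(a,b,\epsilon_1,\epsilon_2)$ in a non-empty subset of $\C^9$ which is open in the usual topology. This subset contains a point with algebraically independent coordinates, and the statement is invariant under ${\rm Aut}(\C)$. So it holds at all such points. Any cover $E'\to E$ deforms with $E$, and an elliptic surface over a curve of genus $1$ is not uniruled. The general case therefore follows from Lemma \ref{lemspec1}.
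\end{proof}

\section{The $K3$ surfaces with Picard number $10$}

Let $\mathcal U\subset\C^{10}$ be the open set of triples $(a,b,q)$ for which the Weierstrass surface \eqref{eqK3}, with coefficients viewed as forms of degrees $8$ and $12$ on $\PP^1$, has only rational double points. Its minimal resolution $X$ is a $K3$ surface.

Let $T$ be the transcendental space of $X$. The Clifford algebra $\Cl(T)$ has a polarizable Hodge structure of weight one, given by left multiplication by a circle in $\Spin(T_\R)$. Let $A$ be an abelian variety with $H^1(A,\Q)=\Cl(T)$, and let
\[
\kappa:T\longrightarrow\End(\Cl(T))\simeq H^1(A,\Q)\otimes H^1(A,\Q)
\]
be left multiplication. The variety $A$ is isogenous to the square of the Kuga--Satake variety defined by the even Clifford algebra. The usual map $v\mapsto(x\mapsto vxv_0)$ for that variety \cite{vG} is obtained from $\kappa$ by composing with homomorphisms of abelian varieties.

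\begin{theorem}\label{thmK3}
The surfaces parametrized by $\mathcal U$ have $7$ moduli.
\begin{itemize}
\item[a)] Every such surface is dominated by a product of curves.
\item[b)] For every such surface, $\kappa$ is induced by an algebraic cycle.
\item[c)] The very general one has Picard number $10$ and Hodge group $\SO(T)$, and the Hodge conjecture holds on $X^k\times A^l$ for all $k,l\ge0$.
\end{itemize}
\end{theorem}

\subsection{The family}

The general $X$ is the quadratic twist of the rational surface $R$ by $q=(s-s_1)(s-s_2)$. It has twelve nodal fibres and two fibres of type $I_0^*$. The fibration determines $R$ and $\{s_1,s_2\}$, the set of twelve singular values has finitely many symmetries, and a $K3$ surface has only countably many elliptic fibrations. So the number of moduli is that of the data $(a,b,s_1,s_2)$ modulo the scalings of $s$ and of $(x,y)$, namely $9-2=7$.

Let $E'$ be the curve with function field $\C\big(s,\sqrt{q(s)},\sqrt{q(-s)}\big)$. It is a bidouble cover of $\PP^1$ with four branch points, hence has genus $1$. The functions $u=s^2$ and $w=s\sqrt{q(s)q(-s)}$ map it to the elliptic curve
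\[
w^2=u(u-s_1^2)(u-s_2^2),
\]
and this map is necessarily \'etale. As $q(s)$ is a square on $E'$, the surface of Theorem \ref{thmDPC} dominates $X$. Together with Lemma \ref{lemspec1}, this proves part a) of Theorem \ref{thmK3}.

\begin{proposition}\label{propgeneric}
For very general $X$ we have $T\simeq\mathbb U^{2}\oplus\langle-1\rangle^{8}$ over $\Q$, and the Hodge group of $T$ is $\SO(T)$.
\end{proposition}

\begin{proof}
The zero section and the components of the fibres span $\mathbb U\oplus D_4(-1)^2$. Let $T_0\subset H^2(X,\Q)$ be the orthogonal complement. By Witt cancellation, $T_0\simeq\mathbb U^2\oplus\langle-1\rangle^8$.

Fix $R$ and $s_2$, and choose a coordinate on $\PP^1$ in which $s_2=\infty$. Let $S$ be the Stokes matrix of $R$ in this coordinate. Part b) of Proposition \ref{propS} did not use the symmetry, so $S+S^\tr=S(2+N)$ is invertible. The graph which joins $i$ and $j$ when $\langle\delta_i,\delta_j\rangle\ne0$ is connected, because the $\delta_i$ span a plane. Hence the local system $\cL$ attached to $S$ by Lemma \ref{lemrefl} is irreducible of rank $12$.

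Its Stokes datum $(S,-S^\tr)$ is the tensor product of $(S,S^\tr)$ with $(1,-1)$, the datum of the rank one local system with monodromy $-1$ at the origin. By the Leray spectral sequence, the cohomology group in Theorem \ref{thmFourier} is then $T_0\otimes\C$, for $s_1=z$. So, as $s_1$ varies, the spaces $T_0\otimes\C$ form the local system $\cL$.

For very general $s_1$, the monodromy preserves the space of Hodge classes of $T_0$ and normalizes the algebra $K$ of Hodge endomorphisms. The former is a proper subspace, hence zero, and $T=T_0$. Then $K$ is a field \cite{Za}. Let $\tau$ be a reflection in the monodromy group. For $h\in K$, the element $\tau h\tau^{-1}-h$ of $K$ has rank at most $2$, so it vanishes. Thus $K$ preserves the line $\im(1-\tau)$, and $K=\Q$. By Zarhin's theorem \cite{Za}, the Hodge group is $\SO(T)$.
\end{proof}

\subsection{The Kuga--Satake correspondence}

The following is a form of the universal property of the Kuga--Satake construction (cf. \cite{GV}). We include the proof.

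\begin{proposition}\label{propKS}
Let $X$ be a $K3$ surface with Hodge group $\SO(T)$, where $\dim T\geq8$ is divisible by $4$. If $X$ is dominated by a product of curves, then $\kappa$ is algebraic.
\end{proposition}

\begin{proof}
A dominant map $C_1\times C_2\dashrightarrow X$ induces an algebraic morphism
\[
\gamma:T\longrightarrow H^1(C_1,\Q)\otimes H^1(C_2,\Q),
\]
which is not zero on $H^{2,0}(X)$. Let $\mathfrak h$ be the complex Lie algebra of the Hodge group of $H^1(C_1\times C_2\times A)$. The Hodge group of $A$ is $\Spin(T)$, so $\mathfrak h=\mathfrak{so}(T_\C)\oplus\mathfrak h'$. Both ideals are defined over $\Q$, and $\mathfrak h'$ acts trivially on $T$ and on $H^1(A)$. Let $\mu=(\mu_0,\mu')\in\mathfrak h$ be the element which acts on $H^{p,q}$ by $(p-q)/2$. Its conjugates under ${\rm Aut}(\C)$ generate $\mathfrak h$.

Choose irreducible summands $Q_i\subset H^1(C_i,\C)$ such that $\gamma$ has a non-zero component in $Q_1\otimes Q_2$. Write $Q_i=Q_i^0\otimes Q_i'$ according to the decomposition of $\mathfrak h$. Then $T_\C$ occurs in $Q_1^0\otimes Q_2^0$. The only eigenvalues of $\mu$ on $Q_i$ are $\pm\frac12$, whereas $\mu_0$ has three eigenvalues on $T_\C$. So neither $Q_i^0$ is isomorphic to $T_\C$, and consequently neither is trivial.

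It follows that $\mu_0$ is not a scalar on $Q_i^0$, which forces $\mu'$ to be a scalar on $Q_i'$. The spectrum of $\mu_0$ is symmetric about $0$, so this scalar is $0$ and $\mu_0$ has eigenvalues $\pm\frac12$. The largest eigenvalue of $\mu_0$ is the first coordinate of the highest weight. Hence $Q_i^0$ is a half-spin representation.

The same argument applies to all the conjugates of the pair $(Q_1,Q_2)$ under ${\rm Aut}(\C)$. So all the conjugates of $\mu'$ annihilate $Q_i$, and $\mathfrak h'$ acts trivially on $Q_i$.

Since $4$ divides $\dim T$, the representation $T_\C$ occurs once in the tensor product of the two half-spin representations and does not occur in their tensor squares. Thus $Q_1$ and $Q_2$ are the two half-spin representations, and $H^1(A,\C)$ is a sum of copies of them. Therefore $\kappa$ is a linear combination of maps $(\varphi_1\otimes\varphi_2)\circ\gamma$ and of their images under the exchange of the two factors, where $\varphi_i:H^1(C_i,\C)\to H^1(A,\C)$ is $\mathfrak h$-linear. Each $\varphi_i$ is a complex combination of morphisms of Hodge structures of weight one, and these are algebraic. The rational class $\kappa$ is then in the complex span of the algebraic classes, so it is algebraic.
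\end{proof}

Propositions \ref{propgeneric} and \ref{propKS} prove part b) of Theorem \ref{thmK3} for very general $X$. Lemma \ref{lemspec2} extends it to all of $\mathcal U$.

\subsection{The Hodge conjecture for the powers}

We now finish the proof of part c). For $K3$ surfaces of Picard number $16$, the passage from $\kappa$ to the powers of $X$ was studied by Varesco \cite{Va}.

\begin{proposition}\label{propHC}
For very general $X$, the Hodge conjecture holds on every product $X^k\times A^l$.
\end{proposition}

\begin{proof}
The Lefschetz standard conjecture holds for products of surfaces and abelian varieties, and homological and numerical equivalence agree on them \cite{Li}. By \cite{Ja}, their motives generate a semisimple Tannakian category. So the algebraic classes on the $X^k\times A^l$ are exactly the invariants of the group
\[
\mathcal G\subset{\rm GL}(H^2(X))\times{\rm GL}(H^1(A))
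\]
which fixes all of them (see \cite[Chapter 6]{An}). It suffices to show that $\mathcal G$ is contained in the Hodge group $\Spin(T)$.

An element of $\mathcal G(\C)$ commutes with the endomorphisms of $A$. These include the right multiplications of $\Cl(T)$ and the projection on its even part. So the element acts on $\Cl(T_\C)$ as left multiplication by an even unit $h$. It fixes the divisor classes of $X$. As $\kappa$ is algebraic, it acts on $T_\C$ by $v\mapsto hvh^{-1}$; in particular $h$ normalizes $T_\C$ and lies in the Clifford group. Finally it fixes a polarization of $A$, which $h$ multiplies by its spinor norm. Hence $h\in\Spin(T_\C)$.
\end{proof}

\begin{corollary}
For very general $X$, the variety $A$ is isogenous to a power of $A^+\times A^-$, where $A^\pm$ are non-isogenous abelian varieties of dimension $16$ with endomorphism ring $\Z$. All products of copies of $A^+$ and $A^-$ satisfy the Hodge conjecture, and $A^+\times A^-$ contains a surface whose class is exceptional.
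\end{corollary}

\begin{proof}
The Clifford algebra of $\mathbb U^2\oplus\langle-1\rangle^8$ is $M_{64}(\Q)$ and its even part is $M_{32}(\Q)^2$. So the two half-spin representations are defined over $\Q$; they are the $H^1(A^\pm,\Q)$. This gives the first assertion, and the second follows from Proposition \ref{propHC}.

We have $H^2(A^\pm,\Q)\simeq\Q\oplus\bigwedge^4T$, and $\bigwedge^4T$ is irreducible. So $A^+\times A^-$ has Picard number $2$, and the isomorphism between the two copies of $\bigwedge^4T$ is an exceptional class in $H^2(A^+)\otimes H^2(A^-)$. By hard Lefschetz, the Hodge classes in $H_4(A^+\times A^-)$ form a space of dimension at least $4$. They are all algebraic, and the products of divisors span a subspace of dimension $3$.
\end{proof}

\begin{remark}
The $K3$ cover of a very general Enriques surface also has $T\simeq\mathbb U^2\oplus\langle-1\rangle^8$ over $\Q$. Rational Hodge isometries between $K3$ surfaces are algebraic \cite{Bu}, and $\SO(T)(\Q)$ is dense in $\SO(T)(\R)$. So $\kappa$ is algebraic on a dense countable union of $7$-dimensional loci in the $10$-dimensional moduli space of these covers.
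\end{remark}

\begin{remark}
For $E'=E$, Theorem \ref{thmDPC} shows that the $K3$ surfaces $g(u)y^2=x^3+a(u)x+b(u)$ are dominated by products of curves. They form the $6$-dimensional family of elliptic $K3$ surfaces with three fibres of type $I_0^*$, whose very general member has $T\simeq\mathbb U^2\oplus\langle-1\rangle^4$. Proposition \ref{propKS} thus gives another proof of the algebraicity of $\kappa$ for the quadratic space treated in \cite{O2}.
\end{remark}

\appendix
\section{Appendix: Specialization}

Both lemmas are of a standard kind.

\begin{lemma}\label{lemspec1}
Consider a flat projective family of integral surfaces over an irreducible base. If the very general fibre is dominated by a product of curves, then so is every fibre which is not uniruled.
\end{lemma}

\begin{proof}
Joining the given point to a very general one, we reduce to a family $\mathcal Y\to B$ over a smooth curve, with special fibre $Y_0$. The geometric generic fibre is isomorphic, as a scheme, to a very general fibre. So after a finite base change there are two families of curves $\mathcal C_1,\mathcal C_2$ over $B$, which we may take semistable with regular total spaces, and a dominant rational map
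\[
\mathcal C_1\times_B\mathcal C_2\dashrightarrow\mathcal Y
\]
over $B$. The source has only ordinary double points. Blow them up, and then resolve the map by blowing up smooth centres. Each component of the special fibre of the resulting threefold is either ruled or birational to a product of curves. One of these components dominates $Y_0$, and it cannot be ruled.
\end{proof}

\begin{lemma}\label{lemspec2}
If $\kappa$ is algebraic at the very general point of $\mathcal U$, then it is algebraic at every point.
\end{lemma}

\begin{proof}
Let $X_0$ be the given surface, with transcendental space $T'$. As above, we restrict the family to a curve $B$ through a very general point. After a finite base change, and near the given point, the family has a simultaneous resolution \cite{Ar}. The transcendental spaces of the very general fibres form a polarized subvariation $\mathbb T$ of the second cohomology, whose special fibre $\mathbb T_0$ contains $T'$. After another base change, $\Cl(\mathbb T)$ is the first cohomology of an abelian scheme and Clifford multiplication is flat \cite[\S5]{De2}.

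There are only countably many Hilbert schemes. So after one more finite base change, Clifford multiplication is induced by a cycle on the generic fibre. The limit of this cycle in the special fibre induces left multiplication $\mathbb T_0\to\End(\Cl(\mathbb T_0))$.

Now $\Cl(T')$ is a direct summand of $\Cl(\mathbb T_0)$ as a left $\Cl(T')$-module. The inclusion and the projection are morphisms of Hodge structures of weight one, hence algebraic. Restricting left multiplication to $T'$ and composing with them gives the map $\kappa$ of $X_0$.
\end{proof}

\end{document}
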